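# Vertex Separators and Tree Decompositions in Polynomial Time using poly(k, log n) Bits

Claude

*Autonomous unpublished manuscript*

## Abstract

Given an undirected $n$-vertex graph, two vertex sets $S,T$ and an integer $k$, we output either an $S$–$T$ separator of at most $k$ vertices or $k+1$ vertex-disjoint $S$–$T$ paths. The algorithm is deterministic, runs in $n^{O(1)}$ time and uses $(k+\log n)^{O(1)}$ bits of working memory. Both exponents are absolute constants, and the graph is arbitrary. In particular, separators of polylogarithmic size can be found in polynomial time and polylogarithmic space simultaneously.

Within the same bounds we compute a tree decomposition of width $O(k\log k)$ for graphs of treewidth $k$. With an additional factor of $2^{O(k)}$ in the time, and none in the space, the width becomes $4k+4$. We give applications to directed reachability and to Odd Cycle Transversal.

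## 1 Introduction

If a graph is much larger than the available memory, an algorithm cannot even mark the vertices that it has seen. Connectivity in undirected graphs can nevertheless be decided efficiently. Nisan [18] achieved polynomial time with $O(\log^2 n)$ bits, and Reingold [21] reduced the space to $O(\log n)$ bits. The natural next question is how well two vertex sets are connected. This is the problem of Menger's theorem, and it is the central subroutine in the construction of tree decompositions.

We work on a word RAM with a read-only input and a write-only output, and we count the bits of working memory. The parameter $k$ is part of the input, and no hidden constant depends on it.

Testing all sets of $k$ vertices with Reingold's algorithm finds a separator with $O(k\log n)$ bits, but in $n^{k+O(1)}$ time. The NC algorithm for bipartite matching [4] gives polylogarithmic space for every $k$, but its standard small-space simulation takes quasi-polynomial time. Kammer, Meintrup and Sajenko [15] find separators and disjoint paths in graphs of treewidth $k$ in $k^{O(1)}n\log^* n$ time with $O(n+k^2\log k\log n)$ bits.

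The situation for tree decompositions is similar. Elberfeld, Jakoby and Tantau [7] use logarithmic space for every fixed $k$, with a running time whose exponent grows with $k$. The algorithm of [15] is almost linear in $n$, but exponential in $k$, and it needs $\Omega(n)$ bits. Izumi and Otachi [13] obtain polynomial time and sublinear space for $k=O(n^{1/2-\epsilon})$, at the price of width $O(k\sqrt n\log n)$.

We show that polynomial time is compatible with a working memory that is *polynomial in the length of the separator's description*. To our knowledge, no polynomial-time algorithm with polylogarithmic space was known even for separators of size $\log\log n$. Our width $O(k\log k)$ is within a factor $O(\sqrt{\log k})$ of the width that Feige, Hajiaghayi and Lee [8] obtain in polynomial time with unrestricted space.

We have not optimized our exponents. We therefore do not match the running time of [15], and our space is sublinear only for $k\le n^\delta$ with a small constant $\delta>0$. A sublinear dependence on $k$, however, would settle a long-standing question on directed reachability (Lemma 8.3).

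Our algorithm is recursive. For $\rho\approx k\log n$, it makes $\rho^{O(1)}$ calls on graphs that are smaller by a factor $\rho$, so the total number of calls is polynomial. To break the graph apart, we contract a few pieces of a spanning forest. Either we then find a separator, or every small separator meets a contracted piece. In the second case we halve these pieces and try again. A fixed separator has only $k$ vertices, so it can be hit only $O(k\log n)$ times.

Two difficulties remain. First, the bound $k$ must not grow in the recursion, although a path may enter the same subgraph many times. We control this with the potentials of a minimum-cost flow. Second, the subgraphs cannot be stored, and recomputing each one from its parent would cost a polynomial factor per level. We avoid this by taking all spanning forests in the input graph, with only a few stored vertices removed.

Several ingredients have precedents. Coarsening a graph into connected pieces is used by Reed [19] and, to save space, by Hammer, Kammer and Meintrup [12]. Storing paths only on the boundaries of regions is the main idea of [15]. Our halving argument resembles Clarkson's reweighting [5].

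Section 2 collects the tools. Section 3 combines cuts of subgraphs, and Section 4 describes one level of the recursion. Section 5 implements the recursion and proves the main theorem. Sections 6 and 7 construct disjoint paths and tree decompositions, and Section 8 contains applications. The table compares the bounds.

| Task | Time | Bits | Reference |
|---|---|---|---|
| separator | $n^{k+O(1)}$ | $O(k\log n)$ | via [21] |
| separator and paths, treewidth $k$ | $k^{O(1)}n\log^*n$ | $O(n+k^2\log k\log n)$ | [15] |
| **separator and paths, all graphs** | $n^{O(1)}$ | $(k+\log n)^{O(1)}$ | Thms. 5.3, 6.1 |
| width $9k+6$ | $2^{O(k)}n\log\log n\log^*n$ | $O(n+k^2\log^2n)$ | [15] |
| width $O(k\sqrt n\log n)$ | $n^{O(1)}$ | $o(n)$ if $k=O(n^{1/2-\epsilon})$ | [13] |
| **width $O(k\log k)$** | $n^{O(1)}$ | $(k+\log n)^{O(1)}$ | Thm. 7.2 |
| **width $4k+4$** | $2^{O(k)}n^{O(1)}$ | $(k+\log n)^{O(1)}$ | Thm. 7.2 |

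## 2 Preliminaries

The input graph $G$ is undirected and has vertex set $\{1,\dots,n\}$, where $n\ge2$ and $k\le n$. We write $N(U)$ for the set of vertices outside $U$ with a $G$-neighbor in $U$. An *$S$–$T$ separator* is a vertex set that meets every path from $S$ to $T$. It may contain vertices of $S\cup T$. Logarithms are binary.

**Theorem 2.1** (Reingold [21]). *Whether two vertices of an undirected graph are connected can be decided in logarithmic space, and hence in polynomial time.*

A constant number of logspace algorithms can be composed in logarithmic space. Similarly, a polynomial-time algorithm can read the output of another one by restarting it for every bit. The time stays polynomial and the space bounds add up.

For $W\subseteq V(G)$, let $F_W$ be the lexicographically first spanning forest of $G-W$. It contains an edge exactly if the ends of that edge are not connected by smaller edges of $G-W$. We root each tree at its least vertex. By Theorem 2.1, roots and parents in $F_W$ are computable from $G$ and $W$ in logarithmic space.

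**Lemma 2.2** (grouping). *Let $q$ be a positive integer. A sequence of items with nonnegative weights of total at most $q\theta$ can be divided into fewer than $2q$ consecutive groups, each of which has weight at most $\theta$ or is a single item.*

*Proof.* Start a new group whenever the current nonempty group together with the next item weighs more than $\theta$. Any two consecutive groups then weigh more than $\theta$. ∎

**Definition 2.3** (network, cut, separation). A *network* $M$ is an undirected graph whose vertices are *unit* or *infinite*, according to their capacity, with two distinguished infinite vertices $s$ and $t$. A *cut* is a set of unit vertices that meets all $s$–$t$ paths. The minimum size of a cut is $\lambda(M)$, which is $\infty$ if there is no cut. A *separation* is a pair $(L,R)$ with $L\cup R=V(M)$, $s\in L\setminus R$, $t\in R\setminus L$, and no edge between $L\setminus R$ and $R\setminus L$. It is *minimum* if $L\cap R$ is a minimum cut.

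Every cut equals $L\cap R$ for some separation. If $(L,R)$ and $(L',R')$ are minimum separations, then so are their *meet* $(L\cap L',R\cup R')$ and their *join* $(L\cup L',R\cap R')$, because the sizes of the two new cuts add up to $2\lambda(M)$. By Menger's theorem, $\lambda(M)$ is the maximum number of $s$–$t$ paths that share no unit vertex.

## 3 Combining Cuts without Increasing Their Size

In this section we cut a network that consists of a small stored part and several large parts. The large parts are accessed only by asking for small cuts.

**Definition 3.1** (cells, query). A *cell partition* of $M$ divides $V(M)$ into a set $P\supseteq\{s,t\}$ of *explicit* vertices and *cells* $V_1,\dots,V_r$, with no edge between different cells.

A *query* to cell $i$ consists of a bound $\kappa'$ and a network of the following form. Choose a set $J$ of unit vertices outside $P$. Take $M[V_i\setminus J]$ and add *new* vertices, namely a source, a sink and some unit vertices. Each new vertex *represents* a subset of $P\cup J$ and is adjacent to those vertices of $V_i\setminus J$ that have a neighbor in this subset. The edges between new vertices are arbitrary. The answer is a cut of size at most $\kappa'$, or the statement that none exists.

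**Lemma 3.2.** *Given $\kappa$ and a cell partition of $M$, we can compute a minimum cut or determine that $\lambda(M)>\kappa$ with $(|P|+r+\kappa)^{O(1)}$ queries, adjacency tests, further steps and words of memory. Every query has $\kappa'\le\kappa$, $|J|\le\kappa|P|$, and at most $2\kappa+4$ new vertices.*

*Proof.* We run the primal-dual algorithm for minimum-cost flows [9] without storing the flow inside the cells.

Replace each vertex $v$ by an in-node $v^-$, an out-node $v^+$ and a *vertex arc* $(v^-,v^+)$ with the capacity of $v$. Replace each edge $uv$ by *edge arcs* $(u^+,v^-)$ and $(v^+,u^-)$ of infinite capacity. Delete $s^-$ and $t^+$. The vertex arcs of explicit vertices cost $1$, and all other arcs cost $0$. An edge with an end in $V_i$ *belongs* to cell $i$, as do its arcs. The edges inside $P$ belong to an additional empty cell $V_0$, whose queries we answer ourselves.

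We maintain an integral acyclic $s^+$–$t^-$ flow $f$ of value $j\le\kappa$ and an integral potential $\pi$ with $\pi(s^+)=0$ such that

$$\pi(b)\le\pi(a)+\mathrm{cost}(a,b)\quad\text{for every residual arc }(a,b).\tag{1}$$

Reverse arcs have the negated cost. A residual arc is *tight* if equality holds. Initially, $f$ and $\pi$ are zero.

**Stored information.** By (1), along an arc that carries flow, $\pi$ grows by at least the cost of the arc. Call $z\notin P$ a *jump* if $\pi(z^+)>\pi(z^-)$, and let $J$ be the set of jumps. The vertex arc of a jump is not residual, so a jump is a unit vertex that carries flow. The vertices in $P\cup J$ and their nodes are *special*. We have:

$$\pi\text{ never increases along an edge arc or the vertex arc of a non-special vertex.}\tag{2}$$

Decompose $f$ into $j$ paths and remove the vertex arcs of special vertices. We call the remaining subpaths *segments*. A segment leads from a special out-node to a special in-node through one cell, and its potential is constant by (2). The potential strictly increases on every removed arc. Hence *at most $j$ segments have any given potential*.

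Let $H_{i,d}$ consist of the edge arcs of cell $i$ and the vertex arcs of $V_i\setminus J$, restricted to arcs whose ends both have potential $d$. In this digraph no arc enters a special out-node or leaves a special in-node. Every tight residual arc is either a residual arc of some $H_{i,d}$ or comes from the vertex arc of an explicit vertex.

We store $J$, the potentials of the special nodes, and the multisets $\mathrm{St}_{i,d}$ and $\mathrm{En}_{i,d}$ of the starts and ends of the segments in $H_{i,d}$. These data determine the flow through every explicit vertex.

**Searching.** A *hop* is a pair $(p,q)$ of distinct special nodes joined by a residual path of some $H_{i,d}$. Such a path exists exactly if $H_{i,d}$ has a flow with one more unit of supply at $p$ and one more unit of demand at $q$ than $f$ has.

To test this, start from $\mathrm{St}_{i,d}$ and $\mathrm{En}_{i,d}$. If $p$ is an out-node, add it to the starts, and otherwise remove it from the ends. If $q$ is an in-node, add it to the ends, and otherwise remove it from the starts. If a removal is impossible, there is no hop. Otherwise we have $g\le\kappa+1$ starts and equally many ends, and the case $g=0$ is trivial.

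Create one new unit vertex for each start and each end, representing the corresponding vertex of $M$. Join the starts to the source and the ends to the sink. Join a start to an end if the corresponding edge belongs to cell $i$. A query with bound $g-1$ tells us whether this network has $g$ paths that share no unit vertex. Each of these paths contains exactly one start and one end. Both have potential $d$, so the path stays in $H_{i,d}$ by (2). Thus one query decides the test.

Testing all pairs gives the set $R_0$ of special nodes that are reachable from $s^+$ along tight residual arcs.

**Augmenting.** Suppose that $t^-\in R_0$. Choose a shortest sequence of hops and tight residual vertex arcs from $s^+$ to $t^-$. The paths of two hops in the same $H_{i,d}$ share no node, since otherwise a single hop would shorten the sequence. All paths are therefore arc-disjoint, and we can push one unit along them. This preserves (1), and we update the multisets as in the hop test.

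A cycle in the new flow has constant potential and hence contains no special node. Discarding it affects neither (1) nor the stored data. If the value reaches $\kappa+1$, we report that $\lambda(M)>\kappa$.

**Raising the potential.** Suppose that $t^-\notin R_0$. Let $R^*$ be the set of all nodes reachable from $s^+$ along tight residual arcs, and fix $i$ and $d$. No segment enters $R^*$. Hence the number $g$ of segments of $H_{i,d}$ that leave $R^*$ is the number of starts in $R_0$ minus the number of ends in $R_0$. Call these segments *crossing*. The arcs of $H_{i,d}$ that leave $R^*$ are saturated vertex arcs, one on each crossing segment.

We query cell $i$ with bound $g$ and two nonadjacent new vertices. The source represents the special vertices whose out-node has potential $d$ and is in $R_0$. The sink represents those whose in-node has potential $d$ and is not in $R_0$. By (2), the $g$ saturated arcs give a cut, so the query returns some cut $C_{i,d}$. This cut consists of exactly one vertex of each crossing segment.

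Let $R$ consist of $R_0$ and, for all $i$ and $d$, the nodes reachable in $H_{i,d}$ from $R_0$ without a vertex arc of $C_{i,d}$. Since $C_{i,d}$ is a cut, $R$ contains no further special node. We claim that no tight residual arc leaves $R$. This is clear for explicit vertex arcs and their reverses, and for forward arcs of $H_{i,d}$. For the reverse arcs of a segment there are two cases.

- The segment ends in $R_0$. Then it starts in $R_0$, avoids $C_{i,d}$, and lies in $R$.
- The segment ends outside $R_0$. Then each of its nodes in $R$ comes before a vertex arc of $C_{i,d}$ on the segment. If there is such a node, the segment is crossing, and exactly its nodes before that arc lie in $R$.

We now add $1$ to the potential of every node outside $R$, which preserves (1). The new jumps are exactly the vertices of the sets $C_{i,d}$. We add their out-nodes to the starts and their in-nodes to the ends. We remove the entries of former jumps whose two potentials have become equal, and regroup the multisets by potential.

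**Efficiency.** Each raise increases $\pi(t^-)$ by one, and we stop when $\pi(t^-)=|P|$. Then some $d\in\{0,\dots,|P|-1\}$ differs from $\pi(v^-)$ for all explicit $v\ne s$. By (1), no residual arc leaves the set of nodes of potential at most $d$. The special vertices $v$ with $\pi(v^-)\le d<\pi(v^+)$ thus form a cut of size $j$, which is minimum.

There are at most $|P|$ raises and $\kappa+1$ augmentations. Each flow path contains at most $|P|$ jumps, so $|J|\le\kappa|P|$. The remaining bounds follow. ∎

## 4 Shrinking an Instance by a Factor $\rho$

Fix $\rho=(k+2)\lceil\log n\rceil$ for the entire recursion. Every recursive call works on a network of the following kind.

**Definition 4.1** (instance). An *instance* consists of

- disjoint sets $U,W\subseteq V(G)$, where the vertices in $U$ are called *real*,
- a network on a set $Q$ of *ports*, which contains $s$ and $t$,
- a set $W_q\subseteq W$ for every port $q$,
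- a map $\varphi$ from $N(U)\setminus W$ to the infinite ports, and
- a bound $\kappa\le k$.

Its network $\Gamma$ consists of the network on $Q$ and of $G[U]$ with unit capacities. A real vertex is adjacent to a port $q$ if it has a $G$-neighbor $y$ with $y\in W_q$ or $\varphi(y)=q$. To *solve* the instance is to find a cut of $\Gamma$ of size at most $\kappa$ or to report that none exists.

The sets $W$ and $Q$ will be small enough to be stored, whereas $U$ and $\varphi$ will not. To *promote* a real vertex $z$, we move it from $U$ to $W$ and make it a unit port with $W_z=\{z\}$, keeping its edges to other ports. This does not change $\Gamma$.

We now describe how $\Gamma$ is coarsened. Let $u=|U|$. The *weight* of a set of vertices of $G$ is the number of its real vertices. A set is *heavy* if its weight exceeds $u/\rho$, and *light* otherwise.

We maintain a set $A$ of *anchors* in the heavy trees of $F_W$. It always contains the roots of these trees, and anchors need not be real. The components of $F_W-A$ inside heavy trees are *fragments*. We also maintain a partition of the fragments into *pieces*, and we identify a piece with its vertex set.

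Let $v\in U\setminus A$ lie in a heavy tree. Walk from $v$ towards the root until the first vertex $y\notin U\setminus A$. The part of the walk before $y$ is the *stem* of $v$. The *color* of $v$ is $y$ if $y$ is a real anchor. Otherwise $y\in N(U)\setminus W$, and the color is $\varphi(y)$. All vertices of a stem have the same piece and the same color, and the stem connects $v$ to its color in $\Gamma$.

**Definition 4.2** (block, coarse network). For a set $X$ of pieces, let $D_X$ be the set of their real vertices, and let $U_X=U\setminus(A\cup D_X)$. Every heavy component of $G[U_X]$ lies in a heavy tree. Partition the union of the heavy components by piece and color, and call the parts *blocks*. The *coarse network* $M_X$ arises from $\Gamma$ as follows:

1. Make the real anchors infinite.
2. Identify every vertex of $D_X$ with its color.
3. Identify the vertices of each block to one unit vertex.

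Let $\mu_X:V(\Gamma)\to V(M_X)$ be the resulting map.

The light components of $G[U_X]$ remain unchanged in $M_X$. The stem of a vertex in $D_X$ lies in $D_X$, and the stem of a vertex in a block lies in that block.

**Lemma 4.3.**

1. *The preimage of a cut of $M_X$ is a cut of $\Gamma$. In particular, a cut of $M_X$ without blocks is a cut of $\Gamma$.*
2. *If a cut $Z$ of $\Gamma$ avoids $A\cup D_X$, then $\mu_X(Z)$ is a cut of $M_X$.*
3. *Let $X\subseteq X'$, and let $C'$ be a cut of $M_{X'}$ that contains a block $b'$. Then $M_X$ has a cut of size at most $|C'|$ that contains the block $b\supseteq b'$.*

*Proof.* (1) An $s$–$t$ path of $\Gamma$ maps to an $s$–$t$ walk of $M_X$.

(2) All vertices of $\mu_X(Z)$ are unit. Let $x\notin\mu_X(Z)$. If $x$ has several preimages, then stems that avoid $Z$ connect them to one common color, which is not in $Z$ either. So the preimage of $x$ lies in one component of $\Gamma-Z$. An $s$–$t$ path in $M_X-\mu_X(Z)$ would therefore give one in $\Gamma-Z$.

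(3) Every heavy component of $G[U_{X'}]$ lies in one of $G[U_X]$, so every block for $X'$ lies in a block for $X$. Apply (2) to the preimage of $C'$. Each vertex of $C'$ contributes one vertex to the resulting cut. ∎

**Lemma 4.4.** *Lemma 3.2 can be applied to $M_X$ with fewer than $2\rho$ cells, and with the ports, real anchors and blocks as the explicit vertices, such that every query is an instance with at most $u/\rho$ real vertices. This remains true if we add edges between explicit vertices or make a block infinite.*

*Proof.* Order the light components of $G[U_X]$ by their least vertices. By Lemma 2.2, group them into fewer than $2\rho$ cells of weight at most $u/\rho$. No block is adjacent to a cell.

For every infinite port or real anchor $z$ and every cell $i$, add an infinite *copy* $z_i$ to the cell. Join $z_i$ to $z$, and move all edges between $z$ and the real vertices of the cell to $z_i$. This does not change the cuts.

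Consider a query to cell $i$ with set $J$, which consists of real vertices. Let $U'$ be the set of real vertices of the cell outside $J$, and let
$$W'=W\cup(A\cap U)\cup J .$$
The ports are the copies and the new vertices of the query. Write $W_z=\{z\}$ for $z\in(A\cap U)\cup J$. The copy $z_i$ receives the set $W_z$. A new vertex receives the union of the sets $W_z$ over the unit ports and jumps $z$ that it represents. All edges between ports are listed.

A vertex $y\in N(U')\setminus W'$ lies either in $N(U)\setminus W$ or in $D_X$. Let $\varphi'(y)$ be the copy of $\varphi(y)$ in the first case, and the copy of the color of $y$ in the second. The network of this instance is the query network. ∎

We call these instances *subinstances*. The minimum cut that we find in $M_X$ may contain blocks, and then it need not give a small cut of $\Gamma$. The next lemma removes all such cuts of the current size by contracting a few more pieces. The number of these pieces does not depend on the number of blocks or ports.

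**Lemma 4.5.** *Let $\lambda(M_X)=j\le\kappa$, and let $\mathcal B$ be the set of blocks. With $O(|\mathcal B|^2)$ applications of Lemma 4.4, we can compute $X'\supseteq X$ with $|X'\setminus X|\le4j\rho$ such that no cut of $M_{X'}$ of size at most $j$ contains a block.*

*Proof.* Call a block *critical* if it lies in a minimum cut of $M_X$. A block $b$ is critical exactly if a cut of size $j$ remains after adding the edges $sb$ and $bt$.

Write $b'\preceq b$ if every minimum separation $(L,R)$ with $b\in L$ has $b'\in L$. For $b'\ne b$, this fails exactly if a cut of size $j$ remains after adding the edges $sb$ and $b't$ and making $b'$ infinite. So we can compute the preorder $\preceq$. Let $K_1,\dots,K_m$ be its equivalence classes, listed so that smaller classes come first, and let $\mathcal B_i=K_1\cup\dots\cup K_i$. We need two facts.

*At most $j$ blocks of $\mathcal B_i$ have a neighbor in $\mathcal B\setminus\mathcal B_i$.* We may assume $i<m$. A block that lies in the set $L$ of no minimum separation is above all blocks and belongs to $K_m$. So for $b\in\mathcal B_i$ we can form the meet of all minimum separations with $b\in L$. Its left side contains exactly the blocks $b'\preceq b$. The join of these meets is a minimum separation $(L,R)$ with $L\cap\mathcal B=\mathcal B_i$. The blocks in question lie in $L\cap R$.

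*Each class $K_i$ contains at most $j$ critical blocks.* If there is one, form the meet $(L,R)$ of all minimum separations whose left side contains $K_i$. Each critical block of $K_i$ lies in the right side of one of them, and hence in $L\cap R$.

Now apply Lemma 2.2 to $K_1,\dots,K_m$ with $\theta=u/\rho$, where a class weighs as much as its blocks together. For each group, with last class $K_i$, *mark* the blocks of $\mathcal B_i$ that have a neighbor in $\mathcal B\setminus\mathcal B_i$. If the group is a single class, also mark its critical blocks. At most $4j\rho$ blocks are marked. Let $X'$ consist of $X$ and their pieces.

A heavy component of $G[U_{X'}]$ is covered by unmarked blocks of $M_X$. Unmarked blocks of different groups are not adjacent, so the component lies in one group. This group is heavy and is therefore a single class, whose unmarked blocks are not critical. Consequently, every block of $M_{X'}$ lies in a non-critical block of $M_X$. The claim follows from Lemma 4.3(3). ∎

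**Lemma 4.6.** *By solving subinstances, we can find either a cut of $\Gamma$ of size at most $\kappa$, or a set of $O(\rho^4)$ real vertices that meets every such cut. The computation creates $O(\rho^4)$ anchors and pieces.*

*Proof.* Initially, the anchors are the fewer than $\rho$ roots of heavy trees, and all fragments form one piece. We run $\kappa\lceil\log n\rceil+1\le\rho$ *phases*. A phase starts with $X=\emptyset$ and repeats the following steps.

1. Apply Lemma 4.4 to $M_X$. If $\lambda(M_X)>\kappa$, split all pieces in $X$ as described below and end the phase.
2. If the computed minimum cut contains no block, return it.
3. Otherwise replace $X$ by the set $X'$ of Lemma 4.5.

To *split* a piece of weight $w$, first check whether it has a fragment of weight more than $w/2$. If so, make a weighted centroid of this fragment an anchor, that is, a vertex whose removal leaves components of at most half the fragment's weight. All fragments of the piece now weigh at most $w/2$. Order them by their least vertices. By Lemma 2.2, group them into at most three new pieces of weight at most $w/2$.

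If no phase returns a cut, we return $A\cap U$.

**Correctness.** A cut returned in Step 2 is a cut of $\Gamma$ by Lemma 4.3(1). Suppose that no cut is returned, and that a cut $Z$ with $|Z|\le\kappa$ avoids the final set $A$. At the end of each phase we have $\lambda(M_X)>\kappa$, so $Z$ meets $D_X$ by Lemma 4.3(2). Every phase thus at least halves the weight of the piece of some real vertex of $Z$. This weight is initially at most $n$ and always at least $1$. There can be at most $\kappa\log n$ such phases, a contradiction.

**Efficiency.** By Lemma 4.5, the cut sizes at which one phase executes Step 3 are strictly increasing. They lie between $1$ and $\kappa$, so $|X|\le4\kappa^2\rho\le4\rho^3$. Each split creates at most one anchor and three pieces. ∎

**Corollary 4.7.** *An instance can be solved with at most $\kappa+1$ applications of Lemma 4.6.*

*Proof.* Whenever the lemma returns a set of real vertices, promote them and start again with the new sets $U$ and $W$. After $\kappa+1$ such rounds we have $\kappa+1$ disjoint sets, each of which meets every cut of size at most $\kappa$. Hence there is no such cut. ∎

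## 5 Finding a Vertex Separator using $(k+\log n)^{O(1)}$ Bits

Add to $G$ a vertex $s$ adjacent to all of $S$ and a vertex $t$ adjacent to all of $T$, and let $n$ count them. The initial instance has $W=Q=\{s,t\}$, $W_s=\{s\}$ and $W_t=\{t\}$, and all other vertices are real. Its cuts are the $S$–$T$ separators. We solve it by Corollary 4.7 and treat all subinstances recursively.

**Lemma 5.1.** *The recursion has depth at most $\log_\rho n$. Every instance has $\rho^{O(1)}$ ports, blocks and vertices in $W$. The total number of instances is $n^{O(1)}$.*

*Proof.* An instance at depth $\ell$ has at most $n/\rho^\ell$ real vertices. If $u<\rho$, then there are no light components and no subinstances. This bounds the depth by $\log_\rho n\le\rho$.

The infinite ports of a subinstance are its source, its sink, and one copy of each infinite port and real anchor of its parent. Their number grows by $O(\rho^4)$ per level and is therefore $O(\rho^5)$. An instance starts with at most $2k+2$ unit ports and gains $O(\rho^5)$ by promotion.

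A block is determined by a piece and a color, so there are $O(\rho^9)$ blocks. In Lemma 3.2 we thus have $|P|=O(\rho^9)$ and $|J|=O(\rho^{10})$. Hence $W$ grows by $O(\rho^{10})$ per level.

By Section 4 and Lemma 3.2, each instance has at most $\rho^c$ subinstances for an absolute constant $c$. Each level therefore contains at most $\rho^{c\log_\rho n}=n^c$ instances. ∎

For every active call, the stack holds the following:

- the set $W$, the ports with their edges and sets $W_q$, the promoted vertices, and the number $u$;
- the anchors in order of creation and, for every split, the intervals of least vertices that define the new pieces;
- the set $X$, the intervals that define the cells, and the variables of Sections 3 and 4, where a block is named by its piece and color.

By Lemma 5.1, this takes $\rho^{O(1)}$ bits. It remains to access the information that is not stored.

**Lemma 5.2.** *Given $G$ and the stack as read-only input, $O(\log n)$ bits suffice to decide, for any active instance, whether a vertex is real, and to evaluate $\varphi$, pieces, colors and $\mu_X$.*

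*Proof.* The stack has length $n^{O(1)}$. We give four logspace procedures, each of which takes the level as an argument and calls only earlier procedures. The depth of the composition is therefore constant.

**Pieces.** A vertex $v\notin W\cup A$ lies in a given piece exactly if its root in $F_W$ is an initial anchor and it passes one test for each split in the history of the piece. The test asks whether the least vertex of its component in $F_W-A'$ lies in a stored interval, where $A'$ is the anchor set just after that split. This uses only $G$ and stored lists. In particular, it does not use $U$ or $\varphi$.

**Walls.** We associate with each instance a *wall* $Y\subseteq V(G)\setminus U$ with $N(U)\subseteq Y$. The initial wall is $\{s,t\}$, and promoted vertices are added to the wall. A subinstance starts with the wall
$$Y'=Y\cup A\cup J\cup\textstyle\bigcup X .$$
It has both required properties by the proof of Lemma 4.4. A wall is a union of stored lists and pieces, so we test membership by a loop over the stack.

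**Real vertices.** For $v\in U_X$, the component of $v$ in $G[U_X]$ equals its component in $G-(Y\cup A\cup\bigcup X)$, because $N(U)\subseteq Y$. Thus $v$ lies in a given cell exactly if the latter component has at most $u/\rho$ vertices and its least vertex lies in the interval of the cell. This *cell test* needs only walls, pieces and Theorem 2.1. By induction, a vertex is real at level $\ell$ exactly if it is outside the wall of level $\ell$ and passes the cell tests of all earlier levels. We run these tests one after another.

**Colors and $\varphi$.** To find the color of $v$, follow parents in $F_W$ until the first vertex $y\notin U\setminus A$. Either $y$ is the answer, or we need $\varphi(y)$. By Lemma 4.4, $\varphi(y)$ is the copy of a single value of $\varphi$ or a single color at the preceding level. So the evaluation is a loop that keeps one vertex and one level. When it ends at a real anchor, we return the copy of that anchor at the requested level.

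These procedures also determine $\mu_X$. ∎

**Theorem 5.3.** *Given an undirected $n$-vertex graph, vertex sets $S,T$ and an integer $k$, a deterministic algorithm outputs a minimum $S$–$T$ separator if its size is at most $k$, and otherwise reports that it is larger. The algorithm runs in $n^{O(1)}$ time and uses $(k+\log n)^{O(1)}$ bits.*

*Proof.* Solve the initial instance for $\kappa=0,\dots,k$ and stop at the first cut. Correctness follows from Corollary 4.7 by induction on the recursion.

Besides working on its stored data, a call computes weights, centroids, groups, the list of blocks, and adjacencies. Each of these tasks consists of a constant number of nested loops over the vertices that use Lemma 5.2 and Theorem 2.1. A call therefore takes $n^{O(1)}$ time apart from its subinstances, with an exponent independent of its level. By Lemma 5.1 the total time is polynomial. The space is dominated by the stack. ∎

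Applying the theorem to the line graph gives the same bounds for minimum edge cuts between two vertices.

## 6 Finding Vertex-Disjoint Paths using $(k+\log n)^{O(1)}$ Bits

The separator algorithm never constructs paths in $G$. We obtain them by following Göring's proof of Menger's theorem [10].

**Theorem 6.1.** *Let $\lambda$ be the minimum size of an $S$–$T$ separator. We can output $h=\min\{\lambda,k+1\}$ vertex-disjoint $S$–$T$ paths deterministically in $n^{O(1)}$ time using $(k+\log n)^{O(1)}$ bits.*

*Proof.* Compute $h$ by Theorem 5.3. Add a set $S_0$ of $h$ new vertices adjacent to all of $S$, and a set $T_0$ of $h$ new vertices adjacent to all of $T$. Number the edges $e_1,e_2,\dots$, and let $G_\tau$ consist of all vertices and the first $\tau$ edges.

For sets $A,B$ of size $h$ that are joined by $h$ disjoint paths, we define the edge set $E(A,B)$ of one such family of paths. Let $\tau$ be minimal such that $G_\tau$ contains such a family. If $\tau=0$, then $A=B$, and we put $E(A,B)=\emptyset$.

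Otherwise, let $Z$ be the minimum $A$–$B$ separator of $G_{\tau-1}$ computed by Theorem 5.3. It has size $h-1$, since adding an end of $e_\tau$ gives a separator of $G_\tau$. Let $L$ be the set of vertices reachable from $A\setminus Z$ in $G_{\tau-1}-Z$. Then $e_\tau=xy$ with $x\in L$ and $y\notin L\cup Z$. Of any $h$ disjoint $A$–$B$ paths in $G_\tau$, one avoids $Z$ and passes from $x$ to $y$, and each of the others contains one vertex of $Z$. So $G_{\tau-1}$ contains $h$ disjoint paths from $A$ to $Z\cup\{x\}$, and $h$ disjoint paths from $Z\cup\{y\}$ to $B$. By induction on $\tau$ we can define
$$E(A,B)=E(A,Z\cup\{x\})\;\cup\;\{e_\tau\}\;\cup\;E(Z\cup\{y\},B).$$

In both subfamilies every vertex of $Z$ is the end of a path. Hence the first family lies in $L\cup Z$, and each of its edges has an end in $L$. The second family avoids $L$. Together with $e_\tau$, they form $h$ disjoint $A$–$B$ paths.

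**Efficiency.** To decide whether $e\in E(A,B)$, compute $\tau$ and $Z$ by Theorem 5.3. Answer no if $\tau=0$, and yes if $e=e_\tau$. Otherwise replace $(A,B)$ by the first pair if $e$ has an end in $L$, and by the second pair if not. Since $\tau$ decreases, this loop ends after polynomially many steps, and it stores only the current pair. With this test we trace each path of $E(S_0,T_0)$ and print its inner vertices. ∎

## 7 Tree Decompositions using $(k+\log n)^{O(1)}$ Bits

A *tree decomposition* assigns a *bag* of vertices to each node of a tree such that every edge lies in a bag and the bags containing any given vertex form a nonempty subtree. Its *width* is the largest bag size minus one, and the *treewidth* is the smallest possible width.

We use the following standard fact [6, Section 7.6]. If $G$ has treewidth at most $k$ and $X\subseteq V(G)$, then there is a set $Z^*$ of at most $k+1$ vertices such that every component of $G-Z^*$ contains at most $|X|/2$ vertices of $X$. Moreover, the components can be divided into two sides with at most $2|X|/3$ vertices of $X$ each.

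We say that a set $Z$ *splits* $X$ if $|Z|+|X\cap K|<|X|$ for every component $K$ of $G-Z$. The first part of the next lemma combines ball growing [17] with single-commodity flows, in the spirit of [16].

**Lemma 7.1.** *Let $k\ge2$ and $X\subseteq V(G)$ with $|X|=h$. In each of the following cases, $(k+\log n)^{O(1)}$ bits suffice to find a set $Z$ that splits $X$ or to conclude that the treewidth exceeds $k$.*

1. *$h=O(k\log k)$ is the least positive integer with $h\ge96(k+1)(\lfloor\log h\rfloor+1)$. Then $|Z|\le h/24$, and the time is $n^{O(1)}$.*
2. *$h=3k+4$. Then $|Z|\le k+1$, and the time is $2^{O(k)}n^{O(1)}$.*

*Proof.* (1) Let $\mathcal P$ be the polytope of all pseudometrics $d:X\times X\to[0,1]$ that satisfy

- (a) $\sum_{y\in X}d(x,y)\ge h/2$ for all $x\in X$, and
- (b) $\sum_i d(x_i,y_i)\le k+1$ for every family of disjoint paths in $G$ with ends $x_i,y_i\in X$.

If the treewidth is at most $k$, then $\mathcal P\neq\emptyset$. Indeed, put $d(x,y)=0$ if $x=y$ or both lie in one component of $G-Z^*$, and $d(x,y)=1$ otherwise.

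We give a routine that, for any rational point $d$, finds a violated inequality or the desired set $Z$. All inequalities except (b) can be checked directly, so assume that they hold. By (a), a ball of radius $1/4$ contains at most $2h/3$ points. Let $\ell=\lfloor\log h\rfloor+1$ and $\Delta=1/(4\ell)$.

Start with $A=\emptyset$ and $B=X$. Choose $x\in B$, and let $B_i=\{y\in B: d(x,y)\le i\Delta\}$. Since $2^\ell>h$, some $i<\ell$ satisfies $|B_{i+1}|\le2|B_i|$. Add $B_i$ to $A$ and remove $B_{i+1}$ from $B$. Repeat this until at least $h/6$ points have been removed. The last step removes at most $2h/3$ points. We end with $|A|\ge h/12$, $|B|\ge h/6$, and $d(a,b)>\Delta$ for all $a\in A$ and $b\in B$.

Apply Theorems 5.3 and 6.1 to $A$ and $B$. If there are $4\ell(k+1)$ disjoint $A$–$B$ paths, then their ends violate (b). Otherwise we obtain an $A$–$B$ separator $Z$ with $|Z|<4\ell(k+1)\le h/24$. Every component of $G-Z$ misses $A$ or $B$ and thus contains at most $11h/12$ vertices of $X$. So $Z$ splits $X$.

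Given a separation oracle, the ellipsoid method finds a point of a rational polyhedron or proves it empty, in time polynomial in the dimension and in the encoding length of a single inequality [11, Theorem 6.4.1]. Run it with our routine, and stop as soon as a set $Z$ appears. If it produces a point of $\mathcal P$, the routine finds $Z$ for that point. If it reports $\mathcal P=\emptyset$, the treewidth exceeds $k$. Apart from the calls to the routine, it needs $h^{O(1)}$ time and bits.

(2) For every partition $X=A\cup B$ with $|A|,|B|\le2k+2$, search for an $A$–$B$ separator of size at most $k+1$. Any such separator splits $X$. If the treewidth is at most $k$, then $Z^*$ shows that some partition succeeds, because $\lfloor2h/3\rfloor=2k+2$. ∎

**Theorem 7.2.** *Given an $n$-vertex graph and $k\ge2$, a deterministic algorithm that uses $(k+\log n)^{O(1)}$ bits either reports correctly that the treewidth exceeds $k$ or outputs a tree decomposition*

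1. *of width $O(k\log k)$ in $n^{O(1)}$ time, or*
2. *of width at most $4k+4$ in $2^{O(k)}n^{O(1)}$ time.*

*Proof.* We use the recursion of Robertson and Seymour [22], with $h$ as in the corresponding case of Lemma 7.1. The root has an empty bag. Every other node is a connected vertex set $D$ with $|N(D)|<h$, and the children of the root are the components of $G$.

If $|D\cup N(D)|\le h$, then $D$ is a leaf with bag $D\cup N(D)$. Otherwise, extend $N(D)$ by the least vertices of $D$ to a set $X$ of size $h$, and apply Lemma 7.1 to $X$ in $G[D\cup N(D)]$. If it returns a set $Z$, the bag is $X\cup Z$, and the children are the components $D'$ of $G[D\setminus(X\cup Z)]$.

Let $K$ be the component of $G[D\cup N(D)]-Z$ that contains $D'$. Then $N(D')\subseteq Z\cup(X\cap K)$. Hence $|N(D')|<h$, and $N(D')$ lies in the bags of both $D$ and $D'$. By induction we obtain a tree decomposition. Its bags have at most $h+|Z|$ vertices.

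**Efficiency.** The tree can be deep, so we keep no stack. A node $D$ is represented by $N(D)$ and its least vertex, and membership in $D$ is decided by Theorem 2.1. The least vertex lies in the bag of $D$ and in no bag of a proper ancestor, so it serves as the name of $D$.

For each vertex $v$, descend from the root through the nodes that contain $v$ until $v$ appears in a bag, remembering the name of the previous node. If $v$ is the name of the final node, print this name, the parent's name and the bag. In total we apply Lemma 7.1 at most $n^2$ times. A preliminary run without output detects whether one of these applications fails. ∎

## 8 Applications

Jain and Tewari [14, Theorem 1] decide reachability in a directed graph in polynomial time with $O(w\log n)$ bits, provided that a tree decomposition of width $w$ of the underlying undirected graph is part of the input. We can remove this assumption.

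**Corollary 8.1.** *Reachability in directed $n$-vertex graphs of treewidth $k$ can be decided in $n^{O(1)}$ time using $(k+\log n)^{O(1)}$ bits, given only the graph. In particular, polynomial time and polylogarithmic space suffice for graphs of polylogarithmic treewidth.*

*Proof.* Try $k=2,3,\dots$ until Theorem 7.2(1) succeeds. Then run the algorithm of [14], and recompute the decomposition whenever it is read. ∎

Biswas, Raman, Satti and Saurabh [2] implement iterative compression for Feedback Vertex Set in small space. Theorem 5.3 makes this possible when the compression step is a separator problem. As an example we consider Odd Cycle Transversal, which asks for at most $k$ vertices whose removal leaves a bipartite graph.

**Corollary 8.2.** *Odd Cycle Transversal can be solved in $3^kn^{O(1)}$ time using $(k+\log n)^{O(1)}$ bits.*

*Proof.* Following Reed, Smith and Vetta [20], insert the vertices one at a time. After an insertion we have a solution $Z$ of size at most $k+1$ for the current graph $G'$. A fixed proper 2-coloring $c$ of $G'-Z$ is computable in logarithmic space by applying Theorem 2.1 to the bipartite double cover.

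Try all ways to delete some vertices of $Z$ and to 2-color the others properly. Each colored vertex forces the opposite color on its neighbors. Let $S$ contain the vertices of $G'-Z$ on which the color given by $c$ is forced, and let $T$ contain those on which the other color is forced. The coloring extends after a further set of deletions exactly if this set is an $S$–$T$ separator of $G'-Z$. Theorem 5.3 finds one within the remaining budget if it exists. ∎

We finish with an obstacle to improving the dependence on $k$. Wigderson [23] asked whether reachability in directed $N$-vertex graphs can be decided in polynomial time with $N^{1-\epsilon}$ bits. The classical polynomial-time algorithm [1] uses $N/2^{\Theta(\sqrt{\log N})}$ bits.

**Lemma 8.3.** *Let $0<\epsilon<1$. If the existence of $k$ disjoint $S$–$T$ paths in undirected graphs can be decided in polynomial time with $k^{1-\epsilon}\log^{O(1)}n$ bits, then directed reachability can be decided in polynomial time with $N^{1-\epsilon}\log^{O(1)}N$ bits.*

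*Proof.* We use the standard reduction to bipartite matching [3]. To test whether $a$ reaches $b\ne a$, let $S=\{v^+:v\ne b\}$ and $T=\{v^-:v\ne a\}$. Add the edge $v^+v^-$ for every $v\ne a,b$, and the edge $v^+w^-$ for every arc $(v,w)$ with $v\ne b$ and $w\ne a$. A family of $N-1$ disjoint $S$–$T$ paths is a perfect matching. A perfect matching corresponds to an $a$–$b$ path together with disjoint cycles and fixed points that cover the other vertices. It therefore exists exactly if $a$ reaches $b$. ∎
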